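\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sk}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\AK}{\mathcal{AK}}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\rK}{\mathrm K}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}
\title[Integrality of colored Kauffman invariants]{An integrality theorem for colored Kauffman invariants: a proof of Mari\~no's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
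\keywords{Affine Kauffman category, colored Kauffman invariant, composite HOMFLYPT invariant, LMOV conjecture, root of unity}

\begin{abstract}
We prove Mari\~no's integrality conjecture for the colored Kauffman and composite HOMFLYPT invariants. It holds for every link in the $3$-sphere, for all colors and all framings. The framed LMOV conjecture, the orthogonal LMOV conjecture of Chen and Chen, and the congruences conjectured by Chen, Liu, Peng and Zhu are proved as well. The main tool is a family of skein relations for power sums which hold to second order at every root of unity. We derive them in the affine Kauffman category and in its oriented counterpart.
\end{abstract}
\maketitle

\section{Introduction}

String theory predicts that the quantum invariants of a link, taken over all colors at once, are governed by integers. In type $A$, this is the LMOV conjecture of Labastida, Mari\~no, Ooguri and Vafa \cite{OV,LMV} on colored HOMFLYPT invariants. Liu and Peng \cite{LP} proved it for links with zero framing. Mari\~no and Vafa \cite{MV} extended the prediction to arbitrary framings.

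In types $B$, $C$ and $D$, the relevant invariants are the colored Kauffman invariants. Building on \cite{BFM}, Mari\~no \cite{Ma} found that they have to be combined with the HOMFLYPT invariants colored by pairs of partitions, called composite invariants. He conjectured that a certain difference of the two free energies is again governed by integers, which should count non-orientable surfaces. The conjecture has been tested on many links with small colors \cite{Ma,St,MMM}. A congruence modulo $2$ between the two families of invariants was proved by Morton and Ryder \cite{MR}, extending a theorem of Rudolph \cite{Ru}. To our knowledge, the conjecture itself has remained open.

This paper proves it. Our starting point is the affine Kauffman category $\AK$ of Gao, Rui and Song \cite{GRS}. The endomorphisms of its unit object are the possible colors of a knot, and its other morphisms record how a colored knot passes through the remaining strands of a link. We study this passage when $q$ is close to a root of unity. We now set up the notation needed to state the results.

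Let $\F=\Q(q,\delta)$, $\{k\}=q^k-q^{-k}$ and $z=\{1\}$. We treat two cases in parallel. In \emph{case K}, links are unoriented and $\kappa=1$. In \emph{case H}, links are oriented and $\kappa=0$. For an oriented $3$-manifold $N$, let $\Sk(N)$ be the $\F$-space spanned by the isotopy classes of framed links in $N$, including the empty link, subject to
\begin{equation}\label{skein}
J_+-J_-=z(J_0-\kappa J_\infty),\qquad J^{(1)}=\delta J,\qquad
J\sqcup U=\Big(\kappa+\frac{\delta-\delta^{-1}}{z}\Big)J .
\end{equation}
Here $J_\pm$ contain a positive and a negative crossing of two upward strands, $J_0$ is the vertical smoothing and $J_\infty$ is the horizontal one. The link $J^{(1)}$ is obtained by adding a positive curl, and $U$ is the zero-framed unknot. Evaluation gives an isomorphism $\langle\ \rangle:\Sk(S^3)\to\F$ with $\langle\emptyset\rangle=1$.

Let $\C$ be the skein algebra of the thickened annulus. For $Q\in\C$ and a framed knot $K$, write $Q(K)$ for the satellite of $K$ with pattern $Q$. The closures of primitive idempotents form a basis of $\C$. It is denoted by $\{Q_\lambda\}$ in case K and by $\{Q_{\lambda,\mu}\}$ in case H, where $\lambda,\mu$ are partitions.

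Fix a framed oriented link $L=L_1\cup\dots\cup L_r$ in $S^3$, and let $f_i$ be the self-linking number of $L_i$. Take infinite alphabets $\x_i,\y_i$, $1\le i\le r$. For a ring $R$, let $\Lambda_R$ be the ring of formal $R$-linear combinations of products of Schur functions in these alphabets. Define elements of $\Lambda_\F$ by
\begin{align*}
Z^{\rK}&=\sum_{\lambda^1,\dots,\lambda^r}\Big\langle\prod_i Q_{\lambda^i}(L_i)\Big\rangle\prod_i(-1)^{f_i|\lambda^i|}s_{\lambda^i}(\x_i),\\
Z^{\rH}&=\sum_{\lambda^1,\mu^1,\dots,\lambda^r,\mu^r}\Big\langle\prod_i Q_{\lambda^i,\mu^i}(L_i)\Big\rangle\prod_i(-1)^{f_i(|\lambda^i|+|\mu^i|)}s_{\lambda^i}(\x_i)s_{\mu^i}(\y_i).
\end{align*}
Let $p_k$ be the $k$th power sum. The Adams operation $\psi_n$ is the ring endomorphism of $\Lambda_\F$ with $q\mapsto q^n$, $\delta\mapsto\delta^n$ and $p_k\mapsto p_{nk}$ in each alphabet. Let $A\mapsto\widehat A$ be the $\F$-algebra automorphism with $p_k\mapsto p_k/\{k\}$ in each alphabet. It commutes with every $\psi_n$.

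\begin{Defn}\cite{Ma}\label{ref}
The \emph{reformulated invariants} of $L$ are the series $h,g\in\Lambda_\F$ without constant term such that
$$\log Z^{\rH}=\sum_{n\ge1}\frac{\psi_n(h)}{n},\qquad
\log Z^{\rK}-\frac12\log Z^{\rH}\big|_{\y=\x}=\sum_{n\ \mathrm{odd}}\frac{\psi_n(g)}{n}.$$
\end{Defn}

A priori, the coefficients of $\widehat h$ and $\widehat g$ may have numerical denominators, and poles of high order at many roots of unity. Our two main results say that this does not happen.

\begin{Theorem}\label{mainH}
For every framed oriented link in $S^3$, we have $z^2\,\widehat h\in\Lambda_{\Z[z^2,\delta^{\pm1}]}$.
\end{Theorem}

\begin{Theorem}\label{mainK}
For every framed link in $S^3$, we have $z\,\widehat g\in\Lambda_{\Z[z,\delta^{\pm1}]}$.
\end{Theorem}

For example, the unknot with framing $1$ has $z\,\widehat g=-\delta s_{(1)}+(\delta^3-\delta)s_{(2)}$ up to terms of degree at least $3$.

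Mari\~no's invariants $\widehat h_{\lambda^1\cdots\lambda^r}$ and $\widehat g_{\lambda^1\cdots\lambda^r}$, for non-empty $\lambda^i$, are the coefficients of $\prod_i s_{\lambda^i}(\x_i)$ in $z^r\widehat h|_{\y=\x}$ and in $z^r\widehat g$, when all $f_i=0$. His conjecture states that they lie in $z^{r-2}\Z[z^2,\delta^{\pm1}]$ and $z^{r-1}\Z[z,\delta^{\pm1}]$, respectively. So Theorems~\ref{mainH} and~\ref{mainK} prove it, together with its framed version (see \cite{CZ} for composite invariants). Setting $\y=0$ in Theorem~\ref{mainH} gives the framed LMOV conjecture. If moreover all $f_i=0$, one recovers the theorem of \cite{LP}, which is not used here.

L.~Chen and Q.~Chen \cite{CC} proposed a different conjecture, involving Kauffman invariants only. Their partition function uses power sums as colors. By \eqref{cauchyK} below, it is the series $Z'$ in the next statement. Their conjecture is obtained from this statement by passing from Schur functions to power sums.

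\begin{Cor}\label{CC}
Suppose all $f_i=0$. Put $Z'=Z^{\rK}\prod_i\prod_{j\le k}(1-x_{ij}x_{ik})^{-1}$, where $\x_i=(x_{i1},x_{i2},\dots)$, and write $\log Z'=\sum_n\psi_n(g')/n$. Let $g'_{\rm odd}$ be the part of $g'$ which is odd in $\delta$. Then $z^2\,\widehat{g'_{\rm odd}}\in\Lambda_{\Z[z,\delta^{\pm1}]}$.
\end{Cor}

Here is an outline of the proof. As in Konishi's work on Gopakumar--Vafa invariants \cite{Kon}, we treat numerical denominators and poles separately. The former are easily controlled, using \cite{MR} at the prime $2$. The difficulty lies in the poles. When $q^2$ is a primitive $d$th root of unity, a knot colored by the $d$th power sum is transparent to other strands. For the Kauffman bracket, the analogous transparency comes with the Chebyshev--Frobenius homomorphism of Bonahon and Wong \cite{BW}. We need a statement of this kind with one more order of precision, and it is given in Theorem~\ref{frob}. The unoriented smoothing survives in it exactly when $d$ is odd, which accounts for the odd multiple covers in Definition~\ref{ref}. In Section~4 we turn these relations into loop equations, in the spirit of Makeenko and Migdal \cite{MaMi}. Uniqueness of their solution determines all the poles. The main theorems are deduced in Sections~5 and~6. Section~5 also contains the congruences conjectured in \cite{CLPZ}.

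\section{Connections to symmetric functions}

We collect the known facts that will be used. Let $\mathcal K$ be the category of framed tangles modulo \eqref{skein}. Its Karoubi envelope is split semisimple over $\F$ \cite{We,BB,Br}. The simple objects $V_\nu$ are labelled by partitions in case K and by pairs of partitions in case H. Let $|\nu|$ be the total number of boxes of $\nu$, and $c(\nu)$ the sum of their contents. If $V_\nu$ occurs in an object with $n$ endpoints, then $|\nu|\le n$. The full twist acts on $V_\nu$ by
\begin{equation}\label{twist}
\theta_\nu=\delta^{|\nu|}q^{2c(\nu)}.
\end{equation}
In case K, each $V_\nu$ is symmetrically self-dual, as are the irreducible representations of orthogonal groups. So colored strands need no orientation.

Let $D$ be a properly embedded disc in $N$. Then $\Sk(N)$ is obtained from the skein spaces of $N$ cut along $D$ by allowing tangles to slide across $D$. By semisimplicity,
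\begin{equation}\label{cut}
\Sk(N)=\bigoplus_\nu\Sk_\nu ,
\end{equation}
where $\Sk_\nu$ is the skein space of the cut manifold with one endpoint colored by $V_\nu$ on each copy of $D$. The Dehn twist along $D$ acts on $\Sk_\nu$ by $\theta_\nu$.

The elements $Q_\nu\in\C$ multiply like the universal characters of the orthogonal groups, respectively of the general linear groups \cite{BB,HM,Ko}. In case H write $Q_\lambda=Q_{\lambda,\emptyset}$. Let $(a|b)$ be the hook $(a+1,1^b)$. For $k\ge1$ put
$$P_k=\sum_{a+b+1=k}(-1)^bQ_{(a|b)},\qquad B_k=\{k\}P_k,\qquad
e_k=\begin{cases}\kappa,&\text{if $k$ is even,}\\0,&\text{if $k$ is odd.}\end{cases}$$
As a universal character, $P_k+e_k$ is the trace of the $k$th power. In case H, let $P_{-k}$ and $B_{-k}$ be obtained by reversing all orientations. The Cauchy identities for universal characters \cite{Ko} read
\begin{align}
\sum_\lambda Q_\lambda s_\lambda(\x)&=\exp\sum_{k\ge1}\frac1k\Big(P_kp_k(\x)-\frac\kappa2p_k(\x)^2\Big),\label{cauchyK}\\
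\sum_{\lambda,\mu}Q_{\lambda,\mu}s_\lambda(\x)s_\mu(\y)&=\exp\sum_{k\ge1}\frac1k\Big(P_kp_k(\x)+P_{-k}p_k(\y)-p_k(\x)p_k(\y)\Big).\label{cauchyH}
\end{align}
The first holds in both cases, and the second in case H.

We use the topological model of $\AK$ (see \cite{GRS,GH}), and keep the same symbol in case H. Morphisms are combinations of tangles in the thickened annulus which run from one boundary circle to the other. Let $X$ be the strand which crosses the annulus while winding once along its oriented core. Up to inversion, this is the dot of \cite{GRS}. On $n$ strands, all oriented alike in case H, we have commuting dots $X_1,\dots,X_n$. The product $X_1\cdots X_n$ is central, since multiplication by it is the Dehn twist of the annulus.

Any $Q\in\C$ can be placed above or below these $n$ strands. This gives two algebra homomorphisms $Q\mapsto Q_\pm$ from $\C$ to the center of $\End_{\AK}(n)$. The sign is that of the crossings between the core and the strands. Put
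$$\pi_m=\sum_{j=1}^n(X_j^m-\kappa X_j^{-m}),$$
where $m>0$ in case K and $m\neq0$ in case H. Finally, let $\Delta_k\in\C$ be the positive $(k,1)$ torus knot, winding $k$ times along the core, with the framing given by the torus. In case K, it is the bubble with $k$ dots in \cite{GRS}.

\begin{Lemma}\label{known}
Suppose $d,k\ge1$.
\begin{itemize}
\item[(1)] $\langle B_k(U)\rangle=\delta^k-\delta^{-k}+\{k\}(\kappa-e_k)$.
\item[(2)] $P_d(\Delta_k)=e_{dk}-e_d+\delta^d\sum_{a+b+1=dk}(-1)^bq^{d(a-b)}Q_{(a|b)}$.
\item[(3)] $(P_m)_+-(P_m)_-=\{m\}\pi_m$ in $\End_{\AK}(n)$. In particular, $\pi_m$ is central.
\end{itemize}
\end{Lemma}

\begin{proof}
(1) is the value of a power sum at $q^{2\varrho}$, where $\varrho$ is the half sum of positive roots. (2) is the Rosso--Jones formula \cite{RJ}; see \cite{MoMa} for case H and \cite{CC} for case K. That formula says that coloring $\Delta_k$ by a character amounts to applying the $k$th Adams operation to the character and then multiplying each $Q_\nu$ by $\theta_\nu^{1/k}$.

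It suffices to know (3) for $n=1$, since one can pass the strands one at a time. This is Morton's relation \cite{Mo} in case H, and the relation of Morton, Pokorny and Samuelson \cite{MPS} in case K. The latter is also the logarithm of the bubble slide relation in \cite{SW}.
\end{proof}

In case K, one can also read off (3) from the action of $\AK$ on generic Verma modules in \cite[\S\S2--4]{GRS}. Indeed, $P_m+e_m$ acts on the Verma module of highest weight $\mu$ by $\sum_j(q^{2m(\mu+\varrho)_j}+q^{-2m(\mu+\varrho)_j})$. After tensoring with the natural module, the dot acts on the summand of highest weight $\mu\pm\epsilon_j$ by $q^{1\pm2(\mu+\varrho)_j}$.

Write $[\tau^k]$ for the coefficient of $\tau^k$, and $|J|$ for the number of components of a link $J$. Let $\mathcal A=\Z[q^{\pm1},\delta^{\pm1},\{k\}^{-1}\mid k\ge1]$.

\begin{Lemma}\label{bubble}
\begin{itemize}
\item[(1)] For $d,k\ge1$,
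$$B_d(\Delta_k)=\{d\}(e_{dk}-e_d)+\delta^d[\tau^{dk}]\exp\sum_{m\ge1}\frac1m\Big(\{dm\}P_m\tau^m-\frac\kappa2\{dm\}^2\tau^{2m}\Big).$$
\item[(2)] Each $B_m$ is a linear combination of elements $z^{|J|}J$. The coefficients lie in $\Z[z,\delta^{\pm1}]$ in case K and in $\Z[\delta^{\pm1}]$ in case H.
\item[(3)] Each $Q_\nu$ is an $\mathcal A$-linear combination of links. Hence $Z^{\rK},Z^{\rH}\in\Lambda_{\mathcal A}$.
\end{itemize}
\end{Lemma}

\begin{proof}
The specialization $p_m\mapsto v^m-v^{-m}$ sends $s_{(a|b)}$ to $(-1)^b(v-v^{-1})v^{a-b}$ and kills all other non-constant Schur functions. Apply it to \eqref{cauchyK} with $v=q^d$, and compare with Lemma~\ref{known}(2). This gives (1). For $d=1$, we obtain
\begin{equation}\label{gen}
1+z\delta^{-1}\sum_{k\ge1}(\Delta_k-e_k)\tau^k=\exp\sum_{m\ge1}\frac1m\Big(B_m\tau^m-\frac\kappa2\{m\}^2\tau^{2m}\Big).
\end{equation}
Since $\{m\}^2\in\Z[z^2]$, Newton's identities give (2).

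Put $G(\tau)=\sum_nG_n\tau^n=\exp\sum_m(P_m+e_m)\tau^m/m$. The right side of \eqref{gen} equals
$$\Big(\frac{1-q^2\tau^2}{1-\tau^2}\Big)^{\kappa}\frac{G(q\tau)}{G(q^{-1}\tau)}.$$
So $\{n\}G_n$ is a polynomial over $\Z[q^{\pm1},\delta^{\pm1}]$ in the $\Delta_k$ and $G_1,\dots,G_{n-1}$. Every universal character is an integral polynomial in the $G_n$ and their reverses. This proves (3).
\end{proof}

We will also use the familiar consequence of \eqref{skein} that, for $J\subset S^3$,
\begin{equation}\label{poly}
z^{|J|}\langle J\rangle\in\Z[z,\delta^{\pm1}]\ \text{ in case K},\qquad z^{|J|}\langle J\rangle\in\Z[z^2,\delta^{\pm1}]\ \text{ in case H}.
\end{equation}

\section{Skein relations at roots of unity}

Fix a root of unity $\zeta$, and let $d$ be the order of $\zeta^2$. Let $\OO=\OO_\zeta\subset\F$ be the discrete valuation ring of functions regular at $q=\zeta$. It contains $\Q(\delta)$, so $\delta$ remains generic. The element $\{m\}$ is a uniformizer if $d\mid m$ and $m\ne0$, and it is a unit if $d\nmid m$. Put
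$$\hbar=\{d\},\qquad\sigma=(-1)^{d-1},\qquad u=\sigma\delta^d,\qquad
\gamma=\begin{cases}\kappa\hbar,&\text{if $d$ is odd,}\\0,&\text{if $d$ is even.}\end{cases}$$
Both $u-u^{-1}$ and $\omega=u-u^{-1}+\gamma$ are units of $\OO$.

\begin{Defn}
Let $\Sk_\OO(N)\subset\Sk(N)$ be the $\OO$-span of the elements $z^{|J|}J$. Write $A\equiv A'$ if $A-A'\in\hbar^2\Sk_\OO(N)$. Put $\Psi=\sigma B_d$. For a link $J$, let $\Psi(J)$ be the result of coloring every component by $\Psi$.
\end{Defn}

Congruences are preserved by embeddings of $3$-manifolds. If $d>1$, then $\Sk_\OO(N)$ is simply the $\OO$-span of links. By Lemma~\ref{bubble}(2), $B_m$ lies in the lattice $\C_\OO$ of the thickened annulus. So $P_m\in\C_\OO$ whenever $d\nmid m$. This section is devoted to the following result.

\begin{Theorem}\label{frob}
The following relations hold in every oriented $3$-manifold.
\begin{itemize}
\item[(1)] $\Psi(U)=\omega\,\emptyset$, and $\Psi(K^{(1)})\equiv u\Psi(K)$ for every knot $K$.
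\item[(2)] For a crossing between the two components of a two-component link,
$$\frac{\Psi(J_+)-\Psi(J_-)}{d\hbar^2}\equiv\Psi(J_0)-\kappa\Psi(J_\infty).$$
\item[(3)] For a self-crossing of an oriented knot,
$$\Psi(K_+)-\Psi(K_-)\equiv\Psi(K_0)-\gamma\Psi(K_\infty).$$
\end{itemize}
\end{Theorem}

In (3), $K_0$ has two components and $K_\infty$ is a knot. We begin with a computation in $\C$.

\begin{Lemma}\label{torus}
For $k\ge1$, we have $\Psi(\Delta_k)\equiv\gamma e_k+u\,[\tau^k]\exp\sum_{j\ge1}\sigma^jB_{dj}\tau^j/j$.
\end{Lemma}

\begin{proof}
We use Lemma~\ref{bubble}(1). All terms of the exponent lie in $\C_\OO$, and the terms $\{dm\}^2$ can be dropped. If $d\nmid m$, then $\{dm\}P_m\in\hbar\,\C_\OO$. A monomial of degree $dk$ in $\tau$ which contains one such factor contains at least two. So these terms can be dropped too.

Suppose $m=dj$, and put $v=q^m$. Then $\{dm\}/\{m\}=v^{d-1}+v^{d-3}+\dots+v^{1-d}$. This function of $v$ has zero derivative at $v=\pm1$. Hence it is congruent modulo $\hbar^2$ to its value $d\zeta^{dj(d-1)}=d\sigma^j$. Finally, $\sigma\{d\}(e_{dk}-e_d)=\gamma e_k$.
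\end{proof}

Consider two knots $C$ and $K$ which meet at one point. A neighborhood $H$ of $C\cup K$ is a thickened annulus around $C$ together with a handle along $K$. Let $D$ be a disc cutting this handle. Put
$$M=\End_{\AK}(d),\qquad\overline M=M/[\End_{\mathcal K}(d),M],$$
where the annulus of $\AK$ is the one around $C$. Closing $d$ strands through the handle gives a map $\overline M\to\Sk(H)$. By \eqref{cut}, it identifies $\overline M$ with the sum of those $\Sk_\nu$ for which $V_\nu$ occurs in $d$ strands. In particular, we may regard $\xi=\Psi(K)$ as an element of $\overline M$.

Let $M_\OO$ be the $\OO$-span of the tangles in $M$, and let $\overline M_\OO$ be its image in $\overline M$. An element of $M$ which commutes with $\End_{\mathcal K}(d)$ acts on $\overline M$ by left multiplication. If it lies in $M_\OO$, it preserves $\overline M_\OO$. Put $Y=\sigma X_1\cdots X_d$. Then
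\begin{equation}\label{Y}
Y^n\xi=\sigma^n\Psi(K*C^n),
\end{equation}
where $K*C^n$ is the knot obtained by inserting $X^n$ in $K$. Let $\mathcal Z\subset M_\OO$ be the central $\OO$-subalgebra generated by $Y^{\pm1}$ and the $\pi_m$.

\begin{Prop}\label{wheel}
Suppose $d>1$. The ideal $I=\{A\in\mathcal Z\mid A\xi\in\hbar^2\overline M_\OO\}$ contains
\begin{itemize}
\item[(1)] $\pi_m$, if $d\nmid m$,
\item[(2)] $\pi_m-d(Y^k-\kappa Y^{-k})$, if $m=dk$.
\end{itemize}
\end{Prop}

For $d=1$, there is no element as in (1), and the elements in (2) are zero.

\begin{proof}
(1) By Lemma~\ref{known}(3), $\{m\}\pi_m\xi$ is the difference between the two positions of $P_m(C)$ relative to $\Psi(K)$. Since $d\nmid m$, the element $P_m(C)$ is an $\OO$-linear combination of links. Move each of them from one side of $K$ to the other, one strand at a time. At each passage apply Lemma~\ref{known}(3) again, now in a thin annulus around $K$. The change is $\pm\hbar^2$ times a link, or a difference of two links, in which $K$ has been deleted and the moving strand runs $d$ times along it. These links meet $D$ in exactly $d$ points, so they lie in $\overline M_\OO$. As $\{m\}$ is a unit, (1) follows.

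(2) Write $\prod_{j=1}^d(1-X_j\tau)=\sum_ia_i\tau^i$, so that $a_0=1$ and $a_d=-Y$. In case H, Newton's identities and (1) give $a_1,\dots,a_{d-1}\in I$. Taking logarithms gives (2) for $k>0$. For $k<0$, use the $X_j^{-1}$ instead.

In case K, the $a_i$ are not central, and we truncate them. Let $\varepsilon\in\End_{\mathcal K}(d)$ be the central idempotent which projects onto the summands $V_\lambda$ with $|\lambda|=d$. Then $\varepsilon\xi=\xi$. By \eqref{twist}, $\theta_\lambda-\theta_\mu$ is a unit of $\OO$ whenever $|\lambda|\ne|\mu|$. By the Chinese remainder theorem, $\varepsilon$ is a polynomial over $\OO$ in the full twist. So $\varepsilon\in M_\OO$.

Let $T_j$ and $E_j$ be the crossing and the cup-cap on strands $j,j+1$. They generate $\End_{\mathcal K}(d)$, and $\varepsilon E_j=E_j\varepsilon=0$. In the convention of \cite{GRS}, we have $T_jX_jT_j=X_{j+1}$ and $T_j-T_j^{-1}=z(1-E_j)$. These give
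$$[T_j,X_j+X_{j+1}]=z(X_{j+1}E_j-E_jX_{j+1}),\qquad[T_j,X_jX_{j+1}]=0.$$
The other dots commute with $T_j$ and $E_j$. Since $a_i$ is symmetric and of degree at most one in each dot, $\varepsilon a_i\varepsilon$ commutes with $\End_{\mathcal K}(d)$. This conclusion is unaffected by inverting all dots, which replaces $a_i$ by $a_{d-i}a_d^{-1}$. Hence $\varepsilon a_i\varepsilon$ acts on $\overline M$ and preserves $\overline M_\OO$.

Define $\eta_n\in\mathcal Z$ by
$$\sum_n\eta_n\tau^n=\exp\sum_{m\ge1}\frac{\pi_m\tau^m}{m}=\prod_{j=1}^d\frac{1-X_j^{-1}\tau}{1-X_j\tau}.$$
By (1), $\eta_n\in I$ if $d\nmid n$. The sum $\sum_{i=0}^da_i\eta_{dk-i}$ equals $-Y^{-1}$ for $k=1$, and vanishes for $k\ge2$. Multiply it by $\varepsilon$ on both sides and apply it to $\xi$. The terms with $0<i<d$ lie in $\hbar^2\overline M_\OO$. Therefore
$$\eta_d-Y+Y^{-1}\in I,\qquad\eta_{dk}-Y\eta_{d(k-1)}\in I\quad(k\ge2).$$
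Thus $\sum_n\eta_n\tau^n=(1-Y^{-1}\tau^d)/(1-Y\tau^d)$ over the commutative $\Q$-algebra $\mathcal Z/I$. Taking logarithms gives (2).
\end{proof}

Proposition~\ref{wheel} deals with crossings between different components. Self-crossings will be reduced to these by means of the next lemma.

\begin{Lemma}\label{proj}
Suppose $d>1$. Let $D$ be a properly embedded disc in $N$, and let $\Pi$ be the projection onto the summand of \eqref{cut} with $|\nu|=0$.
\begin{itemize}
\item[(1)] $\Pi$ preserves $\Sk_\OO(N)$.
\item[(2)] Suppose a knot $K$ crosses $D$ in two parallel strands, oppositely oriented in case H. Let $K^D$ be obtained by replacing them with a cap and a cup. Then
$$\Pi\Psi(K)\equiv\begin{cases}\omega^{-1}\Psi(K^D),&\text{if $K^D$ has two components,}\\ \gamma\omega^{-1}\Psi(K^D),&\text{if $K^D$ is a knot.}\end{cases}$$
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\theta$ be the Dehn twist along $D$. It sends links to links. On a link which meets $D$ in $n$ points, $\Pi$ agrees with $\prod_{0<|\nu|\le n}(\theta-\theta_\nu)/(1-\theta_\nu)$. The denominators are units by \eqref{twist}. This proves (1).

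The projection of $V_\lambda\otimes V_\lambda^*$ onto the unit object is the cup-cap divided by $\langle Q_\lambda(U)\rangle$. Hence
$$\Pi Q_\lambda(K)=Q_\lambda(K^D)/\langle Q_\lambda(U)\rangle,$$
where every component of $K^D$ is colored by $\lambda$. When $K^D$ is a knot, we are in case K, and this formula uses the symmetric self-duality of $V_\lambda$.

Let $\lambda_b=(d-1-b\,|\,b)$ for $0\le b<d$. By \eqref{cauchyK}, $Q_{\lambda_b}-(-1)^bP_d/d$ is a polynomial over $\Q$ in $P_1,\dots,P_{d-1}$, so it lies in $\C_\OO$. We may therefore write
$$(-1)^b\sigma d\hbar\,Q_{\lambda_b}=\Psi+\hbar R_b,\qquad R_b\in\C_\OO.$$
Summing over $b$ gives $\sum_bR_b=0$. Put $\rho_b=\langle R_b(U)\rangle\in\OO$, so that $\sum_b\rho_b=0$. By Lemma~\ref{known}(1), $\langle\Psi(U)\rangle=\omega$. If $K^D=K'\cup K''$, then
$$\Pi\Psi(K)=\frac1d\sum_{b=0}^{d-1}\frac{(\Psi+\hbar R_b)(K')\,(\Psi+\hbar R_b)(K'')}{\omega+\hbar\rho_b}\equiv\frac{\Psi(K')\Psi(K'')}{\omega},$$
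because the terms linear in $\hbar$ add up to zero. If $K^D$ is a knot, then
$$\Pi\Psi(K)=\sigma\hbar\sum_{b=0}^{d-1}(-1)^b\frac{(\Psi+\hbar R_b)(K^D)}{\omega+\hbar\rho_b}\equiv\sigma\hbar\Big(\sum_{b=0}^{d-1}(-1)^b\Big)\frac{\Psi(K^D)}{\omega}=\frac{\gamma\,\Psi(K^D)}{\omega}.$$
This proves (2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{frob}}]
For $d=1$, the relations are \eqref{skein}. Suppose $d>1$. Since $\Delta_1$ is the core with one positive curl, (1) follows from Lemma~\ref{known}(1) and Lemma~\ref{torus}.

For (2), call the two components $C$ and $K$. By Lemma~\ref{known}(3), $\Psi(J_+)-\Psi(J_-)=\sigma\hbar^2\pi_d\xi$. Now apply Proposition~\ref{wheel}(2) and \eqref{Y}, noting that $K*C=J_0$ and that $K*C^{-1}=J_\infty$ in case K.

For (3), consider the closure of a singular braid with two strands and two double points. Let $N$ be the thickening of this planar graph, a handlebody of genus three. For $s,s'\in\{+,-,0,\infty\}$, let $J_{ss'}$ be the link with state $s$ at the first double point and $s'$ at the second. It is enough to prove (3) in $N$ for the knots $J_{0\pm}$. Indeed, given $K_\pm$ in any $3$-manifold, we can embed $N$ so that $J_{0s'}$ becomes $K_{s'}$, by placing the first double point just below the given crossing.

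Each $J_{\pm\pm}$ has two components, and both crossings are between them. Apply (2) to the alternating sum of the four elements $\Psi(J_{\pm\pm})/(d\hbar^2)$, first at one crossing and then at the other. Comparing the results, we find
\begin{equation}\label{four}
\begin{aligned}
&\Psi(J_{0+})-\Psi(J_{0-})-\kappa\big(\Psi(J_{\infty+})-\Psi(J_{\infty-})\big)\\
&\qquad\equiv\Psi(J_{+0})-\Psi(J_{-0})-\kappa\big(\Psi(J_{+\infty})-\Psi(J_{-\infty})\big).
\end{aligned}
\end{equation}
Let $D$ be the disc through the first double point which runs between the two strands of the smoothing $0$. The links $J_{0s'}$ miss $D$. The other links in \eqref{four} are knots which meet $D$ twice. We have $(J_{\infty\pm})^D=J_{0\pm}$, while $(J_{\pm s'})^D$ is $J_{0s'}$ with a curl of sign $\pm$. Also, $J_{00}$ has two components and $J_{0\infty}$ is a knot. Apply $\Pi$ to \eqref{four}. By Lemma~\ref{proj} and (1),
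$$\Big(1-\frac\gamma\omega\Big)\big(\Psi(J_{0+})-\Psi(J_{0-})\big)\equiv\frac{u-u^{-1}}{\omega}\big(\Psi(J_{00})-\gamma\Psi(J_{0\infty})\big).$$
The two scalar factors are the same unit of $\OO$. This proves (3).
\end{proof}

\section{Loop equations}

We return to the link $L$, and determine the poles of its free energies. Let $t_{i,k}$ be indeterminates of degree $|k|$, where $1\le i\le r$, and where $k>0$ in case K and $k\ne0$ in case H. Let $N_L$ be the exterior of $L$. Put
$$\mathcal E=\prod_{i=1}^r\Big(\exp\sum_k\frac{t_{i,k}P_k}{\{|k|\}}\Big)(L_i),\qquad F=\log\langle\mathcal E\rangle,\qquad
W(A)=\frac{\langle A\cup\mathcal E\rangle}{\langle\mathcal E\rangle}\quad(A\in\Sk(N_L)).$$
Both $F$ and $W(A)$ lie in $\F[[t]]$. We write $F^{\rK}$ and $F^{\rH}$ when the case matters. If $L_i'$ is a parallel copy of $L_i$ along its framing, then
\begin{equation}\label{deriv}
\frac{\partial F}{\partial t_{i,k}}=\frac{W(B_k(L_i'))}{\{k\}^2}.
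\end{equation}

In case K, put $t_{i,-k}=t_{i,k}$ in the following formulas. Define
$$c_i(X)=\sum_{n\in\Z}c_{i,n}X^n=\exp\sum_{k>0}\big(t_{i,k}X^k-t_{i,-k}X^{-k}\big).$$
Suppose that $J^+,J^-\subset N_L$ differ by passing one strand through $L_i$, the superscript being the sign of the crossing. Let $J^-*L_i^n$ be obtained from $J^-$ by inserting $X^n$ in this strand, in an annulus parallel to $L_i$. Exponentiating Lemma~\ref{known}(3) gives
\begin{equation}\label{pass}
W(J^+)=\sum_{n\in\Z}c_{i,n}W(J^-*L_i^n).
\end{equation}
The sum is finite in each degree.

\begin{Lemma}\label{reg}
Keep the notation of Section~3.
\begin{itemize}
\item[(1)] $W$ maps $\Sk_\OO(N_L)$ to $\OO[[t]]$.
\item[(2)] Suppose $K\subset N_L$ is a knot, $A\in\Sk_\OO(N_{L\cup K})$ and $d\mid m$. Then $W(B_m(K)\cup A)\equiv W(B_m(K))W(A)\pmod{\hbar^2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
We show by induction on the degree that the coefficients of $W(z^{|J|}J)$ lie in $\OO$. Move $J$ into a ball disjoint from $L$ by passing strands through $L$. Since $c_i(X)=1$ at $t=0$, equation \eqref{pass} shows that each passage changes a given coefficient by a $\Q$-linear combination of coefficients of lower degree. The links involved all have $|J|$ components. For a link in a ball, $W(J)=\langle J\rangle$, and \eqref{poly} applies. This proves (1).

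Apply (1) to the link $L\cup K$, with new indeterminates $t_{r+1,k}$. Differentiate $W(A)$ with respect to $t_{r+1,m}$, and set the new indeterminates to zero. The result is
$$\{m\}^{-2}\big(W(B_m(K)\cup A)-W(B_m(K))W(A)\big),$$
and it lies in $\OO[[t]]$. This proves (2).
\end{proof}

\begin{Defn}\label{loop}
Let $R$ be a commutative ring, $u\in R^\times$ and $\gamma\in R$. For $1\le i\le r$, let $\beta_i(X)=\sum_n\beta_{i,n}X^n\in R[X^{\pm1}][[t]]$ be equal to $1$ at $t=0$. A \emph{solution of the loop equations} with parameters $(u,\gamma,\beta)$ is an $R[[t]]$-valued invariant $w$ of framed oriented knots in $N_L$, independent of orientation if $\gamma\neq0$, such that
\begin{itemize}
\item[(1)] $w(U)=u-u^{-1}+\gamma$ and $w(K^{(1)})=u\,w(K)$,
\item[(2)] $w(K_+)-w(K_-)=w(K')w(K'')-\gamma\,w(K_\infty)$, where $K_0=K'\cup K''$,
\item[(3)] $w(K^+)=\sum_n\beta_{i,n}w(K^-*L_i^n)$ for a passage through $L_i$.
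\end{itemize}
\end{Defn}

\begin{Lemma}\label{unique}
There is at most one solution with given parameters.
\end{Lemma}

\begin{proof}
Suppose two solutions agree in degrees less than $m$. By (3), their difference in degree $m$ is unchanged when a knot passes through $L$. So it suffices to consider knots in a ball. There, (1) and (2) determine $w$ by induction on the number of crossings of a diagram.
\end{proof}

\begin{Prop}\label{sol}
Let $w_\zeta(K)$ be the class of $W(\Psi(K))$ in $(\OO/\hbar^2)[[t]]$.
\begin{itemize}
\item[(1)] $w_\zeta$ is a solution with parameters $(u,\gamma,c^{(d)})$, where $u,\gamma$ are as in Section~3 and
$$c_i^{(d)}(X)=\exp\sum_{k>0}d\sigma^k\big(t_{i,dk}X^k-t_{i,-dk}X^{-k}\big).$$
\item[(2)] For every framed oriented knot $K\subset N_L$, we have modulo $\hbar^2$
$$\exp\sum_{k\ge1}\frac{\sigma^k\tau^k}{k}W(B_{dk}(K))=1+u^{-1}\sum_{k\ge1}\big(w_\zeta(\Delta_k(K))-\gamma e_k\big)\tau^k.$$
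\end{itemize}
\end{Prop}

\begin{proof}
Conditions (1) and (2) of Definition~\ref{loop} follow from Theorem~\ref{frob}(1),(3) and Lemma~\ref{reg}. For condition (3), we pass $d$ strands through $L_i$. By Lemma~\ref{known}(3),
$$W(\Psi(K^+))=W\Big(\exp\Big(\sum_m\operatorname{sgn}(m)\,t_{i,m}\pi_m\Big)\xi\Big),$$
where $m>0$ in case K and $m\neq0$ in case H. Here $\xi=\Psi(K^-)$, and the knot $C$ of Section~3 is a parallel copy of $L_i$, so that $H\subset N_L$. By Proposition~\ref{wheel}, we may replace the exponential by $c_i^{(d)}(\sigma Y)$. Then \eqref{Y} gives condition (3).

For the second assertion, apply $W$ to Lemma~\ref{torus} in a neighborhood of $K$. By Lemma~\ref{reg}(2), $W$ is multiplicative modulo $\hbar^2$ on products of the $B_{dj}(K)$.
\end{proof}

From now on, we regard $F^{\rK}$ and $F^{\rH}$ as elements of $\Lambda_\F$ via
$$t_{i,k}=(-1)^{f_ik}p_k(\x_i)/k,\qquad t_{i,-k}=(-1)^{f_ik}p_k(\y_i)/k\qquad(k>0),$$
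where $\y=\x$ in case K. Then
\begin{equation}\label{adams}
\psi_d(t_{i,k})=d\sigma^{f_ik}t_{i,dk}.
\end{equation}
Put $F^\circ=F^{\rK}-\frac12F^{\rH}|_{\y=\x}$. A series is called \emph{regular at} $\zeta$ if its coefficients lie in $\OO_\zeta$.

\begin{Theorem}\label{poles}
Let $\zeta$ be a root of unity, and let $d$ be the order of $\zeta^2$. The following series are regular at $\zeta$:
\begin{itemize}
\item[(1)] $F^{\rH}-\frac1d\psi_d(F^{\rH})$,
\item[(2)] $F^\circ-\frac1d\psi_d(F^\circ)$, if $d$ is odd,
\item[(3)] $F^\circ$, if $d$ is even,
\item[(4)] $z^2F^{\rH}$ and $zF^\circ$, if $d=1$.
\end{itemize}
\end{Theorem}

\begin{proof}
None of these series has a constant term, so it suffices to consider their partial derivatives. By \eqref{deriv} and Lemma~\ref{reg}(1), the derivatives with respect to $t_{i,m}$ with $d\nmid m$ are regular. It remains to treat $t_{i,dk}$.

Assume first that we are in case H, or that $d$ is odd. The operation $\psi_d$ maps $\OO_{\zeta^d}$ to $\OO_\zeta$ and sends $z$ to $\hbar$. Since $\zeta^d=\pm1$, Proposition~\ref{sol} shows that $\psi_d\circ w_{\zeta^d}$ is a solution over $\OO_\zeta/\hbar^2$ with parameters $(\delta^d,\gamma,\psi_d(c))$. Here $\psi_d$ fixes $X$. By \eqref{adams}, $\psi_d(c_i)(X)=c_i^{(d)}(\sigma^{f_i+1}X)$.

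We now adjust signs. Let $f(K)$ be the self-linking number of $K$ in $S^3$. Modulo $2$, we have
$$f(K_\pm)\equiv f(K')+f(K'')+1,\qquad f(K^-*L_i^n)\equiv f(K^\pm)+n(f_i+1).$$
Also $\gamma=0$ if $\sigma=-1$. It follows that $K\mapsto\sigma^{f(K)+1}\psi_d(w_{\zeta^d}(K))$ is a solution with parameters $(u,\gamma,c^{(d)})$. By Lemma~\ref{unique},
\begin{equation}\label{lift}
w_\zeta(K)=\sigma^{f(K)+1}\psi_d(w_{\zeta^d}(K)).
\end{equation}
Let $K$ be $L_i'$ or its reverse. Then $f(\Delta_k(K))=k+k^2f_i$. So the right side of Proposition~\ref{sol}(2) at $\zeta$ is obtained from the one at $\zeta^d$ by applying $\psi_d$ to the coefficients and replacing $\tau$ with $\sigma^{f_i+1}\tau$. Comparing the left sides gives
$$W(B_{dk}(L_i'))\equiv\sigma^{f_ik}\,\psi_d\big(W(B_k(L_i'))\big)\pmod{\hbar^2}.$$
Divide by $\{dk\}^2$. By \eqref{deriv} and \eqref{adams}, the derivative of $F-\frac1d\psi_d(F)$ with respect to $t_{i,dk}$ is regular at $\zeta$. This proves (1). Applied in both cases, it proves (2).

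Suppose $d$ is even, and set $\y=\x$ in case H. Then $\gamma=0$ in both cases, so the two solutions $w_\zeta$ have the same parameters. By Lemma~\ref{unique}, they coincide. Proposition~\ref{sol}(2) now gives, with superscripts indicating the case,
\begin{equation}\label{compare}
W^{\rK}(B_{dk}(L_i'))\equiv W^{\rH}(B_{dk}(L_i'))\equiv W^{\rH}(B_{-dk}(L_i'))\pmod{\hbar^2}.
\end{equation}
By \eqref{deriv}, $\partial F^\circ/\partial t_{i,dk}$ is regular at $\zeta$. This proves (3).

Finally, suppose $d=1$. Then $z^2F^{\rH}$ is regular by \eqref{deriv} and Lemma~\ref{reg}(1). After setting $\y=\x$, the parameters of the two solutions agree modulo $z$. So \eqref{compare} holds modulo $z$, and $zF^\circ$ is regular.
\end{proof}

\section{An integrality theorem for composite HOMFLYPT invariants}

We now bring in integrality. Put $\mathcal R=\Z[\delta^{\pm1}]((q))$, which contains $\mathcal A$. Let $\mathfrak m\subset\Lambda_{\mathcal R}$ be the ideal of series without constant term. Write $\Exp(A)=\exp\sum_n\psi_n(A)/n$.

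\begin{Lemma}\label{int}
\begin{itemize}
\item[(1)] $\Exp$ is a bijection from $\mathfrak m$ to $1+\mathfrak m$, and $A\mapsto\widehat A$ preserves $\Lambda_{\mathcal R}$.
\item[(2)] Suppose $a\in\Q\mathcal A\cap\mathcal R$ is regular at every root of unity. If $a\in\Q(z,\delta)$, then $a\in\Z[z,\delta^{\pm1}]$. If $a\in\Q(z^2,\delta)$, then $a\in\Z[z^2,\delta^{\pm1}]$.
\end{itemize}
\end{Lemma}

\begin{proof}
The map $\Exp$ takes sums to products, and takes a monomial $m$ in $q,\delta$ and the letters to $(1-m)^{-1}$. This gives the first claim by induction on the degree. Since $1/\{k\}=-\sum_{j\ge0}q^{k(2j+1)}$, the map $A\mapsto\widehat A$ is the plethystic substitution $\x\mapsto-(q+q^3+\cdots)\x$ in each alphabet. It therefore preserves $\Lambda_{\mathcal R}$.

In (2), the poles of $a$ at non-zero values of $q$ can only be roots of unity. So $a$ is a Laurent polynomial, and its coefficients are integers because $a\in\mathcal R$. An element of $\Z[q^{\pm1}]$ fixed by $q\mapsto-q^{-1}$ lies in $\Z[z]$. If it is also fixed by $q\mapsto q^{-1}$, it lies in $\Z[z^2]$.
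\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{mainH}}]
By Lemmas~\ref{bubble}(3) and~\ref{int}(1), the coefficients of $\widehat h$ lie in $\Q\mathcal A\cap\mathcal R$. Put $A=\widehat h+z^{-2}\sum_ip_1(\x_i)p_1(\y_i)$. It is enough to prove the theorem with $A$ in place of $\widehat h$. By \eqref{cauchyH},
\begin{equation}\label{FA}
F^{\rH}=\sum_{n\ge1}\frac{\psi_n(A)}{n}.
\end{equation}
Since $P_k/\{|k|\}=B_k/\{k\}^2$, Lemma~\ref{bubble}(2) and \eqref{poly} show that the coefficients of $F^{\rH}$ lie in $\Q(z^2,\delta)$. This field is stable under all $\psi_n$. So it contains the coefficients of $A$.

We show by induction on the degree that $z^2A$ is regular at every root of unity $\zeta$. Let $d$ be the order of $\zeta^2$. If $d>1$, then
$$A=\Big(F^{\rH}-\frac1d\psi_d(F^{\rH})\Big)-\sum_{n>1,\ d\nmid n}\frac{\psi_n(z^2A)}{n\{n\}^2}.$$
The first term is regular at $\zeta$ by Theorem~\ref{poles}(1). In a given degree, the sum involves only terms of $z^2A$ of lower degree, and each $\{n\}$ in it is a unit at $\zeta$. If $d=1$, use
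$$z^2A=z^2F^{\rH}-\sum_{n>1}\frac{z^2}{n\{n\}^2}\,\psi_n(z^2A)$$
and Theorem~\ref{poles}(4). Lemma~\ref{int}(2) completes the proof.
\end{proof}

The following congruences were conjectured by Chen, Liu, Peng and Zhu \cite{CLPZ}. The first is known as the Hecke lifting conjecture. The other two are their congruence skein relations, of which Theorem~\ref{frob} is a local form.

\begin{Cor}\label{CLPZ}
In case H, let $\check Z_m(J)\in\Z[z^2,\delta^{\pm1}]$ be the evaluation of $J\subset S^3$ with all components colored by $B_m$. Let $f(J)$ be the sum of their self-linking numbers. Let $p$ be a prime, $[p]=\{p\}/z$ and $\sigma=(-1)^{p-1}$. In $\Z[z^2,\delta^{\pm1}]$, we have
\begin{itemize}
\item[(1)] $\check Z_p(J)\equiv\sigma^{f(J)}\psi_p(\check Z_1(J))\pmod{[p]^2}$,
\item[(2)] $\check Z_p(J_+)-\check Z_p(J_-)\equiv\sigma\check Z_p(J_0)\pmod{[p]^2}$ for a self-crossing,
\item[(3)] $\check Z_p(J_+)-\check Z_p(J_-)\equiv\sigma p\{p\}^2\check Z_p(J_0)\pmod{\{p\}^2[p]^2}$ for a crossing between different components.
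\end{itemize}
\end{Cor}

\begin{proof}
The moduli are monic polynomials in $z^2$, so it suffices to check orders of vanishing at their zeros. Take $L=\emptyset$, so that $W=\langle\ \rangle$. At a zero of $[p]$, we have $d=p$. Then (2) and (3) follow from Theorem~\ref{frob}. For knots, (1) is \eqref{lift}. For links, it follows by applying Lemma~\ref{reg}(2) at $\zeta$ and at $\zeta^p$.

For (3) we also need divisibility by $z^2$. By Lemma~\ref{reg}(2) with $d=1$, both $\check Z_p(J_\pm)$ are congruent modulo $z^2$ to the product of the values of $\check Z_p$ on the components.
\end{proof}

\section{An integrality theorem for colored Kauffman invariants}

The factor $\frac12$ in Definition~\ref{ref} calls for a separate argument at the prime $2$. It rests on the following theorem of Morton and Ryder.

\begin{Theorem}\cite{MR}\label{MR}
For every framed link $L$ and all partitions $\lambda^1,\dots,\lambda^r$,
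$$\Big\langle\prod_iQ_{\lambda^i,\lambda^i}(L_i)\Big\rangle\equiv\psi_2\Big\langle\prod_iQ_{\lambda^i}(L_i)\Big\rangle\pmod 2,$$
where the left side is evaluated in case H and the right side in case K.
\end{Theorem}

By Lemma~\ref{bubble}(3), both sides lie in $\mathcal A$. We read the congruence in $\mathcal A\subset\mathcal R$.

\begin{Lemma}\label{two}
We have $g\in\Lambda_{\mathcal R}$.
\end{Lemma}

\begin{proof}
Reversing the orientation of all strands does not change a HOMFLYPT polynomial, and it interchanges $Q_{\lambda,\mu}$ and $Q_{\mu,\lambda}$. So the terms of $Z^{\rH}|_{\y=\x}$ with $(\lambda^i)_i\ne(\mu^i)_i$ occur in equal pairs. For any $A\in\Lambda_{\mathcal R}$, we have $A^2\equiv\psi_2(A)\pmod2$. Therefore Theorem~\ref{MR} gives $Z^{\rH}|_{\y=\x}\equiv(Z^{\rK})^2\pmod 2$.

Put $\Theta(A)=\Exp(A)^2/\psi_2(\Exp(A))$. Then $\log\Theta(A)=2\sum_{n\ \mathrm{odd}}\psi_n(A)/n$. So
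$$\Theta(g)=(Z^{\rK})^2/Z^{\rH}|_{\y=\x}\in1+2\mathfrak m .$$
Moreover, $\Theta(\mathfrak m)\subset1+2\mathfrak m$. Suppose that the part $g_{<m}$ of $g$ of degree less than $m$ lies in $\mathfrak m$. Then $\Theta(g-g_{<m})=\Theta(g)/\Theta(g_{<m})$ lies in $1+2\mathfrak m$. Its part of degree $m$ is twice that of $g$. The lemma follows by induction on $m$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{mainK}}]
By Lemmas~\ref{bubble}(3), \ref{int}(1) and~\ref{two}, the coefficients of $\widehat g$ lie in $\Q\mathcal A\cap\mathcal R$. The quadratic terms of \eqref{cauchyK} and \eqref{cauchyH} cancel in Definition~\ref{ref}. Hence
$$F^\circ=\sum_{n\ \mathrm{odd}}\frac{\psi_n(\widehat g)}{n}.$$
By Lemma~\ref{bubble}(2) and \eqref{poly}, the coefficients of $F^\circ$ lie in $\Q(z,\delta)$. For odd $n$, we have $\{n\}\in\Z[z]$, so this field is stable under $\psi_n$. It therefore contains the coefficients of $\widehat g$.

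We show by induction on the degree that $z\widehat g$ is regular at every root of unity $\zeta$. Let $d$ be the order of $\zeta^2$, and suppose $d>1$. The series
$$\widehat g+\sum_{n>1\ \mathrm{odd},\ d\nmid n}\frac{\psi_n(z\widehat g)}{n\{n\}}$$
equals $F^\circ-\frac1d\psi_d(F^\circ)$ if $d$ is odd, and equals $F^\circ$ if $d$ is even. It is regular at $\zeta$ by Theorem~\ref{poles}(2),(3). In a given degree, the sum is regular by the induction hypothesis. If $d=1$, use
$$z\widehat g=zF^\circ-\sum_{n>1\ \mathrm{odd}}\frac{z}{n\{n\}}\,\psi_n(z\widehat g)$$
and Theorem~\ref{poles}(4). The theorem now follows from Lemma~\ref{int}(2).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{CC}}]
Since $Z'\in1+\mathfrak m$, Lemma~\ref{int}(1) gives $\widehat{g'}\in\Lambda_{\mathcal R}$. By Definition~\ref{ref},
$$g'=\sum_is_{(2)}(\x_i)+\frac12h|_{\y=\x}+g-\frac12\psi_2(g).$$
The first and last terms are even in $\delta$. By Theorems~\ref{mainH} and~\ref{mainK}, the coefficients of $z^2\,\widehat{g'_{\rm odd}}$ lie in $\Q[z,\delta^{\pm1}]$. They also lie in $\mathcal R$, and hence in $\Z[z,\delta^{\pm1}]$.
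\end{proof}

\end{document}
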